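\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eqdef}{\stackrel{\text{def}}{=}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tw}{\widetilde{w}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\begin{document}

\title{\bf Orthogonal Polynomials from Closure Relations of Arbitrary Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
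\maketitle

\begin{abstract}
Semi-infinite Jacobi matrices satisfying a closure relation of arbitrary
order are characterised. Their polynomials are the orthogonal polynomials
that are eigenfunctions of an operator of finite order, with neither the
order nor the lattice prescribed. Up to a polynomial change of variable,
the lattice is shown to be one of those of the ($q$-)Askey scheme and the
orthogonality functional to be a rational modification of a classical one.
A necessary and sufficient condition is given in terms of Darboux
transformations. In the absence of roots of unity it says that the
polynomials are the images of a classical family under one fixed operator.
This gives the structure of all solutions of Askey's problem on higher order
difference equations, and of its $q$-difference, Wilson and Askey-Wilson
analogues.
\end{abstract}

\section{Introduction}

Orthogonal polynomials always obey a three term recurrence in the degree, but
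only exceptionally an eigenvalue equation in the variable. Equations of second
order lead to the ($q$-)Askey scheme \cite{kls} and its limits. This was shown,
in various settings, by Bochner, Leonard, Gr\"unbaum-Haine, Terwilliger and
Vinet-Zhedanov \cite{bochner,leonard,gh,terw,vz}. Odake and Sasaki \cite{os}
approached the question through a Jacobi matrix $\cH$ and a diagonal matrix
$\eta$, tied by a {\em closure relation\/} for the double commutator
$[\cH,[\cH,\eta]]$. They found that $\eta(x)$ has one of five forms and, under
a polynomial ansatz, determined $\cH$.

Odake \cite{odake} later introduced closure relations of arbitrary order
\eqref{clos}, in connection with the multi-indexed polynomials (see also
\cite{odake2}). For a Jacobi matrix such a relation means that the dual
polynomials are eigenfunctions of an operator of finite order. Its solution
therefore involves two old problems: that of Krall \cite{krall} on differential
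operators and that of Askey \cite{askey} on difference operators. Many
solutions have been constructed by Darboux transformations
\cite{gy,vz01,hi,duran,di,ad}. Castillo and Shapiro \cite{cs} have recently
solved Krall's problem. For difference operators of arbitrary order we know of
no result showing that the Darboux construction is exhaustive.

In this paper we treat all orders and all lattices at once. We assume only that
the off-diagonal entries of $\cH$ do not vanish and that the entries of $\eta$
are eventually distinct. No positivity and no ansatz is used. Theorem
\ref{thm1} states that the Stieltjes series of $\cH$ is
\[
  S(z)=r_1(z)\,S_v\bigl(\pi(z)\bigr)+r_2(z),
\]
with $v$ classical, $\pi$ a polynomial and $r_1,r_2$ rational. Theorem
\ref{thm2} gives a necessary and sufficient condition. The polynomial $\pi$
cannot be dispensed with. It accounts for operators with reflections, such as
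those of \cite{tvz}.

Several ingredients have precedents. The link between commutator relations and
bispectrality is due to Duistermaat and Gr\"unbaum \cite{dg}. The rationality
of the recurrence coefficients (Lemma \ref{lem:rat}) and the local bounds in
the second half of Appendix A have counterparts for differential operators in
\cite{cs}, where that case is also described in finer detail than here.
Difference equations for Stieltjes series go back to Magnus \cite{magnus}.
Lemma \ref{lem:two} is a first order instance of a known type of result
\cite{ss}. Sufficiency in Theorem \ref{thm2} uses the standard device of
bispectral Darboux transformations \cite{bhy,gy}. The main new steps are the
determination of the lattice and the count of singularities for difference
operators.

Section two translates the closure relation into a statement about an operator
on polynomials. Section three recalls the classical functionals and states the
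results. The lattice is determined in section four and the functional in
section five, which completes the proof of Theorem \ref{thm1}. Theorem
\ref{thm2} is proved in section six. Section seven gives examples and section
eight a summary. Appendix A contains the local estimates needed in
\S\ref{sec:count}.

\section{Hamiltonian and Closure Relation}

Let $\cH=(\cH_{x,y})$, $x,y=0,1,\ldots$, be a complex symmetric tridiagonal
matrix with
\[
  b_x\eqdef\cH_{x,x},\qquad a_x\eqdef\cH_{x,x-1}^2\neq0\quad(x\geq1).
\]
In \cite{os} these are $B(x)+D(x)$ and $B(x-1)D(x)$. The monic dual polynomials
are defined by
\begin{equation}
  zp_x(z)=p_{x+1}(z)+b_xp_x(z)+a_xp_{x-1}(z),\qquad p_0=1,\quad p_x=0\ \ (x<0).
  \label{rec}
\end{equation}
They are orthogonal for a {\em regular\/} functional $u$, that is
$u(p_xp_y)=h_x\delta_{x,y}$ with $h_x\neq0$. Its {\em Stieltjes series\/}
$S(z)\eqdef\sum_{n\geq0}u(z^n)z^{-n-1}$ is not rational. If $\tilde p_x$ is the
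polynomial part of $p_xS$, then
\[
  \hat p_x\eqdef p_xS-\tilde p_x=h_xz^{-x-1}+\cdots,
\]
and both $\tilde p_x$ and $\hat p_x$ satisfy the recurrence for $x\geq1$.

Let $\eta$ be a diagonal matrix {\em whose entries $\eta(x)$ are distinct from
some $x$ on}. This is part of the definition throughout. The {\em closure
relation of order $K$\/} is
\begin{equation}
  (\ad\cH)^K\eta=\sum_{i=0}^{K-1}\bigl((\ad\cH)^i\eta\bigr)R_i(\cH)+R_{-1}(\cH),
  \label{clos}
\end{equation}
where the $R_i$ are polynomials of any degree. The case $K=2$ is that of
\cite{os}. Finite matrices always satisfy such a relation, by the
Cayley-Hamilton theorem, so only infinite ones are considered.

\subsection{The dual operator}

Define $\Theta$ on $\C[z]$ by $\Theta p_x=\eta(x)p_x$. We say that
$F(z,\zeta)=\sum F_{ij}z^i\zeta^j$ {\em annihilates\/} a linear map
$\cB:\C[\zeta]\to\C[z]$ if $\sum F_{ij}z^i\cB(\zeta^jf)=0$ for all $f$. We call
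$\cB$ {\em finite\/} if it is annihilated by a polynomial that is monic, up to
a constant factor, in each variable. Sums and products of finite operators are
finite, as one sees by taking products and resultants of the annihilating
polynomials.

Applying $\ad\cH$ to \eqref{clos} shows that a non-zero polynomial annihilates
$\Theta$. Conversely, if $\Theta$ is finite, expanding $F$ in powers of
$z-\zeta$ gives a relation \eqref{clos}. Assume \eqref{clos} from now on. Let
$\Omega$ be the algebraic closure of $\C(z)$ in the field of Puiseux series at
$z=\infty$.

\begin{lem}
\label{lem:F}
The polynomials annihilating $\Theta$ are the multiples of one polynomial $F$,
monic in $\zeta$, with $F(\zeta,z)=\pm F(z,\zeta)$. Every root $z'\in\Omega$ of
$F(z,\cdot)$ is integral over $\C[z]$ and has the form
$z'=qz+\text{\rm lower terms}$, $q\neq0$. In particular $\Theta$ is finite.
\end{lem}

\begin{proof}
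Extend $\zeta^n\mapsto\Theta z^n$ linearly to a map $\Omega[\zeta]\to\Omega$.
The largest ideal in its kernel is non-zero and has a monic generator
$F\in\C(z)[\zeta]$. Hermite interpolation at the roots of $F$ gives
\begin{equation}
  \Theta f=\sum_{z'}\ \sum_{i<\text{mult}(z')}c_{z',i}\,f^{(i)}(z'),\qquad
  c_{z',i}\in\Omega.
  \label{Theta}
\end{equation}
The highest coefficient at each root is non-zero, since $F$ is minimal. Hence a
suitable multiple $f_{z'}$ of $F/(\zeta-z')$ isolates one term:
\begin{equation}
  f(z')=\Theta(f_{z'}f)\qquad(f\in\Omega[\zeta]).
  \label{isolate}
\end{equation}
Take $f=\zeta^n$. All powers $z'^n$ lie in a finitely generated $\C[z]$-module,
and their degrees are at most $n+O(1)$. So $z'$ is integral and of degree at
most one. Thus $F$ is a polynomial, its total degree is $\deg_\zeta F$, and it
divides every annihilating polynomial. Since $\Theta$ and $z$ are symmetric for
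$u$, $F(\zeta,z)$ also annihilates $\Theta$ and must be $\pm F(z,\zeta)$. The
product of the roots then has degree $\deg_\zeta F$, so each has degree one.
\end{proof}

We call the numbers $q$ the {\em characteristic roots}. They generate a group
$\Gamma_0\subset\C^\times$, and we put
\[
  \ell\eqdef\text{the number of roots of unity in }\Gamma_0.
\]
If $\deg R_i\leq K-i$ and $\rho_i$ is the coefficient of $z^{K-i}$ in $R_i(z)$,
each $q\neq1$ solves $(q-1)^K=\sum_{i\geq0}\rho_i(q-1)^i$. For $K=2$ this is
the characteristic equation of \cite{os}. If the roots are positive, as they
are there, then $\ell=1$.

Use \eqref{Theta} to define $\Theta z^n$ for all $n\in\Z$. The coefficient of
$z^{n-l}$ is an exponential polynomial in $n$ with bases in $\Gamma_0$. If it
vanishes for $n\geq0$ it vanishes identically, so only integers $l\geq0$ occur.
Thus $\Theta$ extends continuously to $\C((1/z))$ without raising degrees, and
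$\eta$ extends to $\Z$. Let $\Theta^*$ be the transpose for the pairing
$\langle f_1,f_2\rangle=[z^{-1}]f_1f_2$. It is annihilated by $F$, preserves
$\C[z]$, and satisfies
\begin{equation}
  \Theta^*z^n=\eta(-1-n)z^n+\cdots,\qquad \Theta^*\hat p_x=\eta(x)\hat p_x.
  \label{Thetastar}
\end{equation}
The second formula follows from $\langle\hat p_x,p_y\rangle=h_x\delta_{x,y}$.
It implies
\begin{equation}
  \Theta^*(fS)-(\Theta f)S\in\C[z]\qquad(f\in\C[z]).
  \label{ThetaS}
\end{equation}

\subsection{Rationality of the matrix elements}

The group $\Gamma\eqdef\{q^\ell:q\in\Gamma_0\}$ is free abelian of finite rank.
Let $\C[m][\Gamma]$ be the ring of sequences spanned by the {\em monomials\/}
$m^sq^m$, $s\geq0$, $q\in\Gamma$. By the Skolem-Mahler-Lech theorem \cite{lech},
a non-zero exponential polynomial over a field of characteristic zero has
finitely many integer zeros if no ratio of two of its bases is a root of unity.
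Hence the fraction fields $\mathbb{K}$ of $\C[m][\Gamma]$ and
$\mathbb{K}_\Omega$ of $\Omega[m][\Gamma]$ consist of germs of sequences at
$m\to\infty$.

\begin{lem}
\label{lem:rat}
For every $r$, the germs $a_{\ell m+r}$ and $b_{\ell m+r}$ belong to
$\mathbb{K}$.
\end{lem}

\begin{proof}
Write $\Theta z^x=\eta(x)z^x+\eta_1(x)z^{x-1}+\eta_2(x)z^{x-2}+\cdots$ and
$p_x=z^x+\beta_1(x)z^{x-1}+\beta_2(x)z^{x-2}+\cdots$. Then
\[
  \beta_1(x)=\frac{\eta_1(x)}{\eta(x)-\eta(x-1)},\qquad
  \beta_2(x)=\frac{\eta_2(x)+\beta_1(x)\eta_1(x-1)}{\eta(x)-\eta(x-2)}
\]
for large $x$. Finally $b_x=\beta_1(x)-\beta_1(x+1)$ and
$a_x=\beta_2(x)-\beta_2(x+1)-b_x\beta_1(x)$.
\end{proof}

\section{Classical Functionals and Main Results}
\label{sec:class}

A {\em lattice\/} is given by a function $w(t)$ and a shift $g$, as follows.
Two of the lattices also carry a reflection $\iota$ fixing $w$.
\[
  \begin{array}{rlll}
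  \text{(i)}:&w=t,&gt=t+1,&\\
  \text{(ii)}:&w=t^2,&gt=t+1,&\iota t=-t,\\
  \text{(iii)}:&w=t,&gt=qt,&\\
  \text{(iv)}:&w=t+t^{-1},\quad&gt=qt,\quad&\iota t=t^{-1}.
  \end{array}
\]
Here $q$ is not a root of unity. Let $\cC$ be the $t$-line, with $0$ removed in
case (iv). The maps $g$ and $\iota$ act on functions by substitution. Put
\[
  \delta\eqdef gw-w,\quad \tw\eqdef\tfrac12(gw+w),\quad
  \bD f\eqdef\frac{gf-f}{\delta},\quad \bM f\eqdef\frac{gf+f}{2}.
\]
Both $\bD$ and $\bM$ send $\C[w]$ to $\C[\tw]$. We add the continuous case (0),
in which $\bD=d/dw$, $\bM=1$, $\tw=w$ and $\delta=0$. For
$\phi,\psi\in\C[\tw]$, not both zero, set
\begin{equation}
  Y\eqdef\phi\bD+\psi\bM,\qquad N_\pm\eqdef\phi\pm\tfrac12\psi\delta,\qquad
  h\eqdef\max(\deg\phi-1,\deg\psi).
  \label{Y}
\end{equation}
In cases (i)--(iv), $Y=(N_+g-N_-)/\delta$. In every case
\begin{equation}
  Yw^n=d(n)w^{n+h}+\cdots,\qquad d(n)=An+B\ \text{ or }\ Aq^n+B,\quad(A,B)\neq0.
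  \label{d}
\end{equation}

A regular functional $v$ is {\em classical\/} if its Stieltjes series satisfies
the Pearson equation $YS_v=\text{const}$ with $h=1$. Its monic polynomials
$P_m$ are eigenfunctions of a second order operator \cite{ars,cmp}. We recall
why, since we need the eigenvalues. Put
\[
  \cL^*f\eqdef\frac{(1-g^{-1})Yf}{(1-g^{-1})\tw},\qquad
  \cL f\eqdef\frac{N_-\bD f-g^{-1}(N_+\bD f)}{(1-g^{-1})\tw},
\]
or $\cL^*f=(Yf)'$ and $\cL f=(\phi f')'-\psi f'$ in case (0). The product rule
gives $\cL^*(fS_v)-(\cL f)S_v\in\C[w]$ for polynomials $f$. Neither operator
raises degrees. Applying $\cL^*$ to the negative part of $P_mS_v$ therefore
yields
\begin{equation}
  \cL P_m=\mu_mP_m,\qquad
  \mu_m\propto m\,d(-m-1)\ \text{ or }\ (1-q^m)\,d(-m-1).
  \label{mu}
\end{equation}
These are the families of the ($q$-)Askey scheme, with complex parameters and
with the Bessel polynomials included. One of them is the Chebyshev family,
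$S_v=(w^2-4)^{-1/2}$.

\begin{thm}
\label{thm1}
Suppose that $\cH$ satisfies a closure relation of some order. Then there are a
polynomial $\pi$, a classical functional $v$ and rational functions
$r_1\neq0$, $r_2$ such that
\begin{equation}
  S(z)=r_1(z)\,S_v\bigl(\pi(z)\bigr)+r_2(z).
  \label{main}
\end{equation}
The degree $k$ of $\pi$ divides $\ell$. Moreover, either $v$ is the Chebyshev
functional, or every sequence $\eta(km+r)$ is a polynomial in $m$ (cases
{\rm(0), (i), (ii)}) or a Laurent polynomial in $q^m$ (cases {\rm(iii), (iv)}).
\end{thm}

For $k=1$, \eqref{main} is a composite of Christoffel and Geronimus
transformations \cite{zhed}. The next theorem identifies the transformations
that produce a closure relation.

\begin{thm}
\label{thm2}
The matrix $\cH$ satisfies a closure relation with some $\eta$ if and only if
there are a classical family $\{P_m\}$ and an integer $k\geq1$ with the
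following property. For every residue class modulo $k$ there are integers
$r_\pm$, with $r_+$ in that class, finite operators $\cB,\cB'$ and sequences
$\nu_m$, $c^\pm_m$ such that
\begin{equation}
  (\cB\pm\nu_m\cB')P_m=c_m^\pm\,p_{km+r_\pm}\qquad(m\geq0),
  \label{pair}
\end{equation}
$c^+_m\nu_m\neq0$ for large $m$, and the operator $P_m\mapsto\nu_m^2P_m$ is
finite.

If $\ell=1$ one can take $k=1$ and $\cB'=0$, so that
\begin{equation}
  \cB P_m=c_m\,p_{m+r}\qquad(m\geq0),\qquad c_m\neq0\ \text{ for large }m.
  \label{single}
\end{equation}
\end{thm}

\begin{cor}
Let orthogonal polynomials be eigenfunctions of a non-scalar operator
$\sum_ic_i(t)g^i$ of finite order on one of the lattices {\rm(i)--(iv)}, with
$|q|\neq1$ in {\rm(iii), (iv)}. Then they satisfy \eqref{main} with $\pi$
linear, and they are of the form \eqref{single}.
\end{cor}

Indeed, the eigenvalue is a non-constant polynomial in $x$ or Laurent
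polynomial in $q^x$, so its values are eventually distinct. The characteristic
roots are $1$ or powers of $q$, so $\ell=1$.

\section{Determination of the Lattice}

Join two elements $z_1,z_2\in\Omega$ if $F(z_1,z_2)=0$, and let $O$ be the
connected component of $z$. Let $\cG$ be the group of $\C$-automorphisms
$\gamma$ of $\Omega$ with $\gamma z\in O$. It is generated by
$\Gal\eqdef\Gal(\Omega/\C(z))$ and by the substitutions $z\mapsto z'$ in Puiseux
series, one for each root $z'$ of $F(z,\cdot)$. The substitutions alone generate
a group transitive on $O$. Hence every element of $O$ is integral over $\C[z]$
and has the form $qz+\cdots$ with $q\in\Gamma_0$.

\subsection{A two dimensional module}

Let $\sigma$ be the shift $m\to m+1$ and put
$\mathbf{p}(z)\eqdef{}^t(p_{\ell m}(z),p_{\ell m-1}(z))$. By Lemma \ref{lem:rat},
\[
  \sigma\mathbf{p}(z)=M(z)\mathbf{p}(z),\qquad
  M(z)\in\text{Mat}_2(\mathbb{K}[z]),\quad\det M\in\mathbb{K}^\times.
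\]
The two components of $\mathbf{p}(z)$ are independent over $\mathbb{K}_\Omega$.
Indeed, $p_{x-1}/p_x$ has degree $x$ as a rational map, whereas the values of
an element of $\mathbb{K}_\Omega$ are functions of bounded degree on a fixed
curve. Let $V$ be the $\mathbb{K}_\Omega$-span of these two germs. It contains
every $p_{\ell m+r}(z)$.

For a root $z'$, \eqref{isolate} expresses $p_x(z')$ through the polynomials
$\Theta(z^ip_x)$ with $i$ bounded. By \eqref{rec} and Lemma \ref{lem:rat},
$p_{\ell m+r}(z')\in V$. Therefore $\cG$, acting term by term on sequences, acts
semilinearly on $V$ and commutes with $\sigma$. For every $z'\in O$ there is a
unique $A(z')\in GL_2(\mathbb{K}_\Omega)$ with
\begin{equation}
  \mathbf{p}(z')=A(z')\mathbf{p}(z),\qquad
  \sigma\bigl(A(z')\bigr)M(z)=M(z')A(z').
  \label{A}
\end{equation}

\begin{lem}
\label{lem:S}
For $z'\in O$, $\det A(z')$ belongs to $\Omega^\times$ and
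\begin{equation}
  S(z')=\rho(z')S(z)+\tau(z'),\qquad\rho(z'),\tau(z')\in\Omega,\quad\rho(z)=1.
  \label{Srel}
\end{equation}
The maps $\rho,\tau:O\to\Omega$ commute with $\Gal$.
\end{lem}

\begin{proof}
Let $\Phi(z)$ be the matrix with columns $\mathbf{p}(z)$ and
$\tilde{\mathbf{p}}(z)$, the latter formed from $\tilde p_x$. Its determinant is
non-zero and independent of $z$. By \eqref{A}, $\Phi(z')^{-1}A(z')\Phi(z)$ is
independent of $m$ for large $m$. It has the form
$\left(\begin{smallmatrix}1&\beta\\0&\alpha\end{smallmatrix}\right)$, where
$\alpha=\det A(z')$, and it depends on $z'$ equivariantly under $\Gal$. Applying
it to ${}^t(S(z),-1)$ gives
\[
  A(z')\hat{\mathbf{p}}(z)=\alpha\,\hat{\mathbf{p}}(z')
  +\bigl(S(z)-\beta-\alpha S(z')\bigr)\mathbf{p}(z').
\]
The entries of $A(z')$ have degree at $z=\infty$ bounded in $m$. The degree of
$\hat{\mathbf{p}}$ tends to $-\infty$ and that of $\mathbf{p}$ to $+\infty$. So
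the last coefficient vanishes.
\end{proof}

\subsection{An exponent at \texorpdfstring{$m=\infty$}{infinity}}

The lattice will be read off from the behaviour of $V$ for large $m$.

\begin{lem}
\label{lem:e}
If $O$ is infinite, there is $e\in\Omega$ with an infinite $\cG$-orbit such
that either every $\gamma\in\cG$ maps $e$ to $ce^{\pm1}$, or every
$\gamma\in\cG$ maps $e$ to $c\pm e$. Here the constant $c\in\C$ and the sign
depend on $\gamma$.
\end{lem}

\begin{proof}
{\em Step 1.} There is $\gamma\in\cG$ for which the $\gamma^jz$ are distinct. If
some characteristic root is not a root of unity, take its substitution.
Otherwise $\Gamma_0$ is finite and two elements of $O$ have the same leading
coefficient. Then $O$ contains some $z'=z+cz^s+\cdots$ with $c\neq0$, $s<1$. The
substitution $z^{1/n}\mapsto z^{1/n}(z'/z)^{1/n}$ gives
$\gamma^jz=z+jcz^s+\cdots$.

{\em Step 2.} Put $A_j\eqdef A(\gamma^jz)$, $j\geq0$. The germs
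$(p_x(\gamma^jz))_x$ solve \eqref{rec} with distinct spectral parameters, so
they are independent over $\Omega$. They are recovered from $A_j\mathbf{p}(z)$
by matrices lying in a fixed finite dimensional $\Omega$-space. Hence the $A_j$
span an infinite dimensional $\Omega$-space.

The $A_j$ have a common denominator, by Abramov's argument \cite{abramov}. In
the factorial ring $\Omega[m][\Gamma]$, an element that is proportional to one
of its shifts is a unit, so every prime has an infinite $\sigma$-orbit. Let
$\Delta\in\C[m][\Gamma]$ be a common denominator of $M^{\pm1}$. By \eqref{A},
the pole orders of $A_j$ at a prime $\mathfrak{p}$ and at $\sigma\mathfrak{p}$
differ by at most $2\ord_{\sigma\mathfrak{p}}\Delta$. They vanish far out at
both ends of each orbit. So the poles lie in a finite set and have bounded
order, uniformly in $j$.

Consequently the numerators of the $A_j$ involve infinitely many monomials.
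Choose a basis $q_i$ of $\Gamma$. Consider the non-archimedean absolute values
on $\mathbb{K}_\Omega$, trivial on $\Omega$, for which $\log|m|>0$ and the
$\log|q_i^m|$ are independent over $\mathbb{Q}$. A set of monomials bounded for
all of them is finite: use $\log|m|$ near $1$, one $\log|q_i^m|$ near $\pm1$ and
the others near $0$. So we can fix such an absolute value for which the $A_j$
are unbounded. Let $\widehat{\mathbb{K}}$ be the completion. Its elements are
series in monomials $m^sq^m$, $s\in\Z$, and $\sigma$ and $\cG$ act on it
isometrically.

{\em Step 3.} There is $y\in V$ such that $y,\gamma y$ is a basis. For if
$y_1,y_2$ is a basis, then $y_1$, $y_2$, $y_1+y_2$ and $y_1+zy_2$ cannot all
span $\gamma$-stable lines, since $\gamma z\neq z$. Write
$\gamma^2y=\alpha\gamma y-\beta y$. Then $\beta=\det A_1\cdot\gamma f/f$ for
some $f$, so $|\beta|=1$. If $|\alpha|\leq1$ the $A_j$ would be bounded. Hence
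$|\alpha|>1$.

The map $f\mapsto\beta/(\alpha-\gamma f)$ is a contraction of the unit ball of
$\widehat{\mathbb{K}}$. With its fixed point $f$, put $y_0=\gamma y-fy$. Then
\[
  \gamma y_0=\xi y_0,\qquad \xi=\alpha-\gamma f,\quad|\xi|>1.
\]
Any other $\gamma$-stable line in $\widehat{\mathbb{K}}\otimes V$ has a
multiplier of absolute value $|\xi|^{-1}$. Thus $\sigma$ preserves the line of
$y_0$, say $\sigma y_0=\lambda y_0$. From $\sigma\gamma=\gamma\sigma$ we get
\begin{equation}
  \gamma\lambda/\lambda=\sigma\xi/\xi.
  \label{comm}
\end{equation}
For any $\gamma'\in\cG$, the line of $\gamma'y_0$ is $\sigma$-stable with
multiplier $\gamma'\lambda$. It is equal or complementary to the line of $y_0$.
So, for some $f\in\widehat{\mathbb{K}}^\times$,
\begin{equation}
  \gamma'\lambda=\lambda\,\frac{\sigma f}{f}\qquad\text{or}\qquad
  \gamma'\lambda=\frac{\det M}{\lambda}\,\frac{\sigma f}{f}.
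  \label{twolines}
\end{equation}

{\em Step 4.} For $f\in\widehat{\mathbb{K}}^\times$ let $e_1(f)$ be the leading
coefficient. Let $e_2(f)$ be the coefficient of $m^{-1}$ in the logarithm of
$f$ divided by its leading term. These are homomorphisms to $\Omega^\times$ and
$\Omega$. They commute with $\cG$ and take values in $\C$ on $\det M$. If $f$
has leading monomial $m^sq^m$, then $e_1(\sigma f/f)=q$ and $e_2(\sigma f/f)=s$.
By \eqref{twolines}, $e_1(\lambda)$ and $e_2(\lambda)$ transform in the two ways
stated. Since $|\xi|>1$, the leading monomial of $\xi$ has $q\neq1$ or $s\neq0$.
By \eqref{comm}, $e_1(\lambda)$ or $e_2(\lambda)$ then has an infinite orbit.
\end{proof}

\subsection{The change of variable}

\begin{lem}
\label{lem:lat}
There is a polynomial $w=\pi(z)$, of degree $k$ dividing $\ell$, such that $O$
contains all the roots of $\pi(\zeta)=\pi(z)$ and the following holds. For a
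suitable coordinate $t$, there is a torsion-free group $T$ of translations
(with $w=t$ or $t^2$) or of dilations (with $w=t$ or $t+t^{-1}$) such that every
$\pi(z')$, $z'\in O$, equals $w(\theta t)$ for some $\theta\in T$.
\end{lem}

\begin{proof}
We first define a subgroup $\cG_0\supset\Gal$ with a finite orbit
$O_0\eqdef\cG_0z$. If $O$ is finite take $\cG_0=\cG$.

Otherwise let $\chi$ be the action of $\cG$ on $e$. The group $\chi(\Gal)$ is
finite, so $\chi(\cG)$ is finitely generated. So is its infinite abelian
subgroup $T$ of maps with the plus sign. In the multiplicative case replace $e$
by a power, so that $T$ is torsion-free in both cases. Then $\chi(\Gal)$ has
order at most two. If $\chi(\cG)=T$ put $\cG_0=\ker\chi$. If not, choose an
involution $\iota\in\chi(\cG)$ with $\chi(\Gal)\subset\{1,\iota\}$ and put
$\cG_0=\chi^{-1}\{1,\iota\}$. A non-constant rational function of $e$ is fixed
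by $\cG_0$. It lies in $\C(z)$, so $O_0$ is finite.

Put $k=|O_0|$ and $\pi(z)=\prod_{z'\in O_0}z'$. This is a polynomial of degree
$k$, fixed by $\cG_0$. Since $\C(z)$ has degree $k$ over the fixed field of
$\cG_0$, that field is $\C(w)$. So $O_0$ is the set of roots of
$\pi(\zeta)=\pi(z)$. Their leading coefficients are the $k$-th roots of unity,
so $k$ divides $\ell$. If $O$ is finite we are done, with $t=w$ and $T$ trivial.

If $O$ is infinite, the fixed field of $\ker\chi$ contains $e$. So $\chi(\cG)$
acts faithfully on it, and it has degree one or two over $\C(w)$, according as
$\iota$ is absent or present. The group preserves the integral closure of
$\C[w]$ in this field, because $O$ consists of integral elements. This ring
defines a smooth affine curve with infinitely many automorphisms, which must be
$\C$ or $\C^\times$.

In degree one the curve is the $w$-line. The abelian group $T$ then consists of
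translations, or of dilations with a common centre. In degree two, $\iota$
inverts $T$ and the quotient by $\iota$ is the $w$-line. If the curve is $\C$,
we may take $\iota t=-t$, and $T$ consists of translations, since dilations
normalised by $\iota$ would commute with it. If the curve is $\C^\times$, the
torsion-free group $T$ consists of dilations and we may take $\iota t=t^{-1}$.
An affine change of $w$ gives the stated forms. Finally
$\pi(\gamma z)=\gamma w$, and $\iota$ fixes $w$.
\end{proof}

\section{Determination of the Functional}

\subsection{Descent to the variable \texorpdfstring{$w$}{w}}

By Lemma \ref{lem:S},
\begin{equation}
  \tS\eqdef\sum_{z'\in O_0}z'^iS(z')=s_1(z)S(z)+s_2(z),\qquad s_1,s_2\in\C(z).
  \label{tS}
\end{equation}
By Vandermonde's determinant we can choose $i<k$ with $s_1\neq0$. Being a trace,
$\tS$ lies in $\C((1/w))$, and it is not rational. Call $\alpha\tS+\beta$, with
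$\alpha,\beta\in\C(w)$ and $\alpha\neq0$, a {\em modification\/} of $\tS$. To
prove \eqref{main} we must show that some modification is classical.

In the decomposition $\C((1/z))=\bigoplus_{i<k}z^i\C((1/w))$, the operator
$\Theta^*$ is a $k\times k$ matrix. By Lemma \ref{lem:lat}, its entries are
annihilated by a polynomial whose roots are of the form $w(\theta t)$,
$\theta\in T$. As in \eqref{Theta}, each entry is therefore a finite sum
\begin{equation}
  \sum_{\theta,i}c_{\theta,i}(t)\,\theta\,\partial^i,\qquad
  c_{\theta,i}\in\C(t).
  \label{entry}
\end{equation}
Here $\partial=d/dt$ for translations and $\partial=t\,d/dt$ for dilations. Let
$T_*$ be the group generated by the $\theta$ that occur. There are three cases:
\begin{itemize}
\item[(a)] $T_*$ is trivial. We are then in case (0) and take $t=w$.
\item[(b)] $T_*$ is infinite cyclic and no derivative occurs. We are then, after
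rescaling, on one of the lattices (i)--(iv), with $g$ a generator of $T_*$.
\item[(c)] $T_*$ has rank at least two, or is non-trivial and a derivative
occurs.
\end{itemize}

Choose $\varphi\in\C[w]$, $\varphi\neq0$, so that $\varphi s_1$, $\varphi s_2$,
$\varphi/s_1$ and $\varphi s_2/s_1$ lie in $\C[z]$. Let $X$ be an entry of
$\varphi\,\Theta^{*n}\varphi$, $n\geq1$. By \eqref{ThetaS} and \eqref{tS} we
have, for $f\in\C[w]$,
\begin{equation}
  X(f\tS)=(X'f)\tS+X''f,\qquad Xf,\ X'f,\ X''f\in\C[w],
  \label{X}
\end{equation}
where $X'$ is an entry of $(\varphi/s_1)\Theta^n\varphi s_1$. Thus
\begin{equation}
  X\text{ and }X'\text{ raise degrees by at most a constant }C
  \text{ independent of }n.
  \label{C}
\end{equation}
Properties \eqref{X} and \eqref{C} pass to any modification of $\tS$, if $X$ is
multiplied on both sides by a fixed polynomial and $C$ is enlarged.

In cases (a) and (b) {\em the orders of the operators $X$ are unbounded}.
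Otherwise there would be a non-trivial relation $\sum f_n(w)\Theta^{*n}=0$.
Applied to $\hat p_x$ it gives $\sum f_n(w)\eta(x)^n=0$ for all $x$, which is
impossible.

Take $n=1$ in \eqref{X} and choose $f$ to isolate the terms of \eqref{entry}, as
in \eqref{isolate}. We find that
\[
  \cN\eqdef\C(t)+\C(t)\tS\subset\C((1/t))
\]
is stable under $T_*$, and under $\partial$ if a derivative occurs.

Suppose that $\tS\in\C(t)$. Since $\tS$ is a non-rational series in $1/w$, this
forces $w=t+t^{-1}$. Then $\tS$ is a modification of $(w^2-4)^{-1/2}$, and
\eqref{main} holds with the Chebyshev functional. {\em In the rest of this
section we assume $\tS\notin\C(t)$}, so that $\cN$ has dimension two.

\subsection{Local models}

Let $\varepsilon$ be a local parameter at a point $P$ of the $t$-line, and put
$\cO=\C[[\varepsilon]]$. A {\em model\/} at $P$ is a submodule $\cO+\cO S_P$ of
the completion $\cN_P$, where $S_P=\alpha\tS+\beta$ with
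$\alpha,\beta\in\C((\varepsilon))$, $\alpha\neq0$. The series $\tS$ defines a
model $\Lambda_P$ at every point. If finitely many of these are changed, the new
family is again defined by a single $\alpha\tS+\beta$ with
$\alpha,\beta\in\C(t)$, by partial fractions. When there is a reflection, we can
take $\alpha,\beta\in\C(w)$ provided that the family is $\iota$-invariant and
has $\iota$-invariant generators at the fixed points of $\iota$.

A non-trivial $g\in T_*$ identifies $\cN_{gP}$ with $\cN_P$. Since
$g\tS=\rho\tS+\tau$ with $\rho,\tau\in\C(t)$, the models at $P$ and $gP$ agree
for all but finitely many $P$. So along an infinite orbit the models at $g^lP$
are eventually constant as $l\to\pm\infty$. We denote the two limits by
$\Lambda^\pm$.

\begin{lem}
\label{lem:two}
If $\tS\notin\C(t)$, then $\cN$ cannot be stable under two independent
translations, or two independent dilations, or under $\partial$ and one such map
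of infinite order. In particular case {\rm(c)} does not occur.
\end{lem}

\begin{proof}
Work on $\C$ for translations and on $\C^\times$ for dilations. Let $g$ be the
first map. The families $\Lambda^\pm$ are $g$-invariant, and they differ on
finitely many $g$-orbits at most.

Suppose that $g'$ is an independent second map. It preserves the models of $\tS$
at almost all points and commutes with $g$, so it preserves both families
$\Lambda^\pm$. Since $g'$ has no finite orbit on the set of $g$-orbits,
$\Lambda^+=\Lambda^-$. Suppose instead that $\partial$ acts. Then $\Lambda^\pm$
are $\partial$-stable, for the same reason. A $\partial$-stable model is spanned
by the vectors killed by $\partial$, so it is unique. Again
$\Lambda^+=\Lambda^-$.

This common family differs from that of $\tS$ at finitely many points, so it is
defined by some $S_1=\alpha\tS+\beta$. Then $gS_1=\rho S_1+\tau$, where $\tau$
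is regular and $\rho$ is a unit. On $\C$, $\rho$ is constant. On $\C^\times$,
write $gt=qt$ and $\rho=ct^n$. If $g't=q't$ has the unit $c't^{n'}$, commutation
gives $q'^n=q^{n'}$. If $\partial S_1=\rho'S_1+\tau'$, it gives
$n=g\rho'-\rho'$, a Laurent polynomial without constant term. Either way $n=0$.

So $gS_1-cS_1$ is a polynomial, respectively a Laurent polynomial. Comparing
coefficients in $\C((1/t))$ shows that $S_1$ is one too. This contradicts
$\tS\notin\C(t)$.
\end{proof}

\subsection{Counting the singularities}
\label{sec:count}

We now show that, in cases (a) and (b), some modification of $\tS$ satisfies
\begin{equation}
  \phi\,\bD\tS+\psi\,\bM\tS=\omega,\qquad\phi,\psi,\omega\in\C[\tw],
  \label{pearson}
\end{equation}
with $(\phi,\psi)\neq0$, $\deg\phi\leq2$ and $\deg\psi\leq1$. Case (a) is treated
in Appendix A. Here we assume (b). Write
\[
  X=\sum_{|i|\leq j}c_ig^i,\qquad g^i\tS=\rho_i\tS+\tau_i,\qquad\rho=\rho_1.
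\]
Then $X'=\sum c_i\rho_ig^i$ and $X''=\sum c_i\tau_ig^i$. Replacing $g$ by
$g^{-1}$ if necessary, we may assume that $c_j\neq0$ for a sequence of operators
with $j\to\infty$.

On the lattices (ii) and (iv), extend $\iota$ to $\cN$ by $\iota\tS=\tS$. Since
$X$, $X'$ and $X''$ preserve $\C[w]$, $\iota$ exchanges their $i$-th and
$(-i)$-th coefficients. So $\iota g^i\iota=g^{-i}$ on $\cN$ for every $i$ that
occurs, and hence for $i=1$. The elements $1$, $\bD\tS$, $\bM\tS$ are fixed by
the involution $g\iota$, so they are dependent over $\C(\tw)$. On (i) and (iii)
this dependence is immediate. Thus \eqref{pearson} holds for some
$\phi,\psi,\omega$ without a common zero. We have
\[
  \bD\tS=\frac{\omega-\psi\tS}{N_+},\qquad\rho=\frac{N_-}{N_+}.
\]
Therefore
\begin{equation}
  \ord_PN_+=\min\{n\geq0:\ \varepsilon^n\bD\tS\in\Lambda_P\}.
  \label{ordN}
\end{equation}

Put $w_i=g^iw$. Extend $X$ linearly to polynomials in an indeterminate $W$ whose
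coefficients are functions of $t$, and apply \eqref{X} to
$\prod_{i=-j}^{j-1}(W-w_i)$. This shows that
\[
  \hat c\eqdef c_j\prod_{i=-j}^{j-1}(w_j-w_i),\qquad\hat c\rho_j,\qquad
  \hat c\tau_j
\]
are regular on $\cC$. By \eqref{C},
\begin{equation}
  \hat c=O(w^{2j+C}),\qquad\hat c\rho_j=O(w^{2j+C})\qquad
  \text{at each pole of }w.
  \label{growth}
\end{equation}
We compare this upper bound with a lower bound on the number of zeros.

\begin{lem}
\label{lem:zeros}
After a modification of $\tS$ that does not depend on $j$, the function $\hat c$
has at least $(j-1)Z$ zeros on $\cC$, where $Z$ is the number of zeros of $N_+$.
Zeros are counted with multiplicity.
\end{lem}

\begin{proof}
We choose the models orbit by orbit. Only finitely many will be changed.

{\em An infinite orbit $t_l=g^lt_0$ not stable under a reflection.} Use
$\Lambda^-$ for $l\leq0$ and $\Lambda^+$ for $l>0$. If there is a reflection,
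use the reflected choice on the reflected orbit. By \eqref{ordN}, $N_+$ vanishes
on the orbit at most at $t_0$. Its order $\kappa$ there is the least $n\geq0$
with $\varepsilon^n\Lambda^+\subset\Lambda^-$. At $t_{-l}$, $0\leq l<j$, the
element $g^j\tS$ generates $\Lambda^+$ together with $1$, and
$\hat c\,g^j\tS\in\Lambda^-$. So $\hat c$ vanishes to order at least $\kappa$ at
these $j$ points.

{\em An orbit stable under $\iota$.} Label it so that $gt_l=t_{l+1}$ and
$\iota t_l=t_{-l}$, with $l\in\Z$ or $l\in\Z+\frac12$. Use the parameters
$t=t_l+\varepsilon$, or $t=t_le^\varepsilon$. When all the $\cN_{t_l}$ are
identified, $\iota$ becomes a semilinear involution, written as a bar, with
$\bar\varepsilon=-\varepsilon$ and $\overline{\Lambda^+}=\Lambda^-$. Write
$\Lambda^+=\cO+\cO\Sigma$ and put
\[
  \kappa\eqdef\min\{n\geq0:\ \varepsilon^{n-1}(\Sigma-\bar\Sigma)\in\Lambda^-\}.
\]
This does not depend on the choice of $\Sigma$, since
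$(f-\bar f)/\varepsilon\in\cO$ for $f\in\cO$. Use $\Lambda^+$ for $l>0$ and
$\Lambda^-$ for $l<0$.

If $l\in\Z+\frac12$, then $\delta$ has a simple zero at $t_{-1/2}$. By
\eqref{ordN}, $N_+$ has order $\kappa$ there and no other zero on the orbit.

If $l\in\Z$, we must still choose the model at $t_0$. Let $S_*=\bar S_*$ be the
image of $\tS$ at $t_0$, and write $\Sigma=(S_*-\beta)/\alpha$. Absorbing the
even part of $\beta$ in $S_*$, we may take $\beta$ odd. Then
\[
  \Sigma-\bar\Sigma=\Bigl(\frac{\bar\alpha}{\alpha}-1\Bigr)\bar\Sigma
  -\frac{2\beta}{\alpha}.
\]
If $\ord\beta\leq\ord\alpha$, then $\kappa=1+\ord\alpha-\ord\beta$. Otherwise
$\kappa$ is $0$ or $1$ according as $\ord\alpha$ is even or odd. In both cases
$n_0\eqdef\ord\alpha-\kappa$ is even and $n_0\leq\ord\beta$. So
$S_0=\varepsilon^{-n_0}S_*$ is $\iota$-invariant, $S_0\in\Lambda^-$, and
$\varepsilon^\kappa\Sigma\in\cO+\cO S_0$. With this model at $t_0$, $N_+$ has at
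most $\kappa$ zeros on the orbit.

Now work at $t_{-l}$ with $0<l<j$, and put $i_0=2l-j$. The shifts $g^j$ and
$g^{i_0}$ lead to the mirror points $t_{j-l}$ and $t_{l-j}$. So $w_j-w_{i_0}$
has a simple zero, and we may take $g^j\tS=\Sigma$, $g^{i_0}\tS=\bar\Sigma$. For
$f=\prod_{i\neq j,i_0}(W-w_i)$, where $|i|\leq j$, \eqref{X} gives
\[
  X(f\tS)-(Xf)\bar\Sigma=\frac{\hat c}{w_j-w_{i_0}}\,(\Sigma-\bar\Sigma)
  \in\Lambda^-.
\]
Hence $\hat c$ vanishes to order at least $\kappa$ at each of these points, of
which there are at least $j-1$.

{\em The fixed point $t=0$ of {\rm(iii)}.} Appendix A gives a model for which
$\ord_0\hat c\geq j\ord_0N_+$.
\end{proof}

Compare Lemma \ref{lem:zeros} with \eqref{growth} and let $j\to\infty$.

On (i) and (iii) we get $\deg N_+\leq2$ from $\hat c$, and $\deg N_-\leq2$ from
$\hat c\rho_j$. So $\deg\phi\leq2$ and $\deg(\psi\delta)\leq2$. This settles
(iii), where $\delta=(q-1)w$. It settles (i) if $\rho(\infty)=1$, because the
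leading terms of $N_\pm$ then cancel in $\psi$. If $\rho(\infty)\neq1$ on (i),
Appendix A improves \eqref{growth} to $O(w^{j+C})$, so that $\deg N_\pm\leq1$.

On (ii), $N_+$ has degree at most four in $t$. Its even and odd parts with
respect to $t\mapsto-1-t$ are $\phi$ and $\frac12\psi\delta$. So
$\deg\phi\leq2$ and $\deg\psi\leq1$.

On (iv), let the powers of $t$ in $N_+$ range from $-n_0$ to $n_\infty$, so that
$Z=n_0+n_\infty$. Since $N_-(t)=N_+(1/(qt))$, the function $\rho$ has a pole of
order $|n_0-n_\infty|$ at $0$ or at $\infty$. By \eqref{growth}, $\hat c$ has at
most $4j+2C-j|n_0-n_\infty|$ zeros. Hence $2\max(n_0,n_\infty)\leq4$, and again
$\deg\phi\leq2$ and $\deg\psi\leq1$.

\subsection{Regularity}
\label{sec:reg}

We have reached \eqref{pearson} with $h\leq1$. It remains to make the functional
regular. For this we use a {\em Christoffel step}.

Let $t_0\in\cC$ be a zero of $N_-$ and put $r=w-w(t_0)$. Define
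$\tilde r=r$ in case (0) and $\tilde r=gr$ on (i), (iii). On (ii), (iv) put
$\tilde r=r\cdot gr/(\tw-\tw(t_0))$. In every case $\tilde r$ is linear in
$\tw$. Then $Y_1\eqdef\tilde rYr^{-1}$ is again of the form \eqref{Y}. In case
(0) this holds because $r$ divides $\phi$. On a lattice its coefficients are
$N_+\tilde r/gr$ and $N_-\tilde r/r$. They are regular; they agree at $t=0$ on
(iii); and they are exchanged by $g\iota$ on (ii), (iv), where $N_+$ vanishes at
$\iota gt_0$. The series $r\tS$ solves \eqref{pearson} for $Y_1$. The number $h$
is unchanged, and $d(n)$ is replaced by a multiple of $d(n-1)$.

The function $d$ has at most one integer zero. If it has one and $N_-$ has no
zero, then $Y$ is a constant multiple of $\bD$ and the zero is $n=0$. So after
finitely many Christoffel steps
\begin{equation}
  d(n)\neq0\qquad\text{for all integers }n<0.
  \label{nonres}
\end{equation}
Subtract the polynomial part of $\tS$. What remains is the Stieltjes series
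$S_v\neq0$ of a functional $v$, and $YS_v$ is a polynomial. By \eqref{d} and
\eqref{nonres}, $h=1$ and $YS_v$ is constant.

Suppose that a Hankel determinant of $v$ vanishes. Then there is a rational
function $S_0$, with a denominator of some degree $n$, such that
$S_v-S_0=O(w^{-2n-2})$. So $Y(S_v-S_0)=O(w^{-2n-1})$. But $Y(S_v-S_0)$ is
rational in $\tw$ with a denominator of degree at most $2n$, so it vanishes. By
\eqref{nonres}, $S_v=S_0$, which is impossible. Hence $v$ is classical and
\eqref{main} is proved.

By \eqref{Thetastar}, the $r$-th diagonal entry of the matrix $\Theta^*$ maps
$w^m$ to $\eta(-1-km-r)w^m+\cdots$. By \eqref{entry}, this coefficient is an
exponential polynomial in $m$ whose bases are the multipliers of $T_*$. In case
(a), and on (i) and (ii), it is a polynomial. On (iii) and (iv) the entry is
$\sum c_ig^i$, and the $c_i$ are bounded at infinity because degrees are not
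raised. So the coefficient is $\sum c_i(\infty)q^{im}$. This completes the proof
of Theorem \ref{thm1}.

\section{Darboux Transformations}

In this section we prove Theorem \ref{thm2}. A sequence indexed by $m$ is
identified with the corresponding diagonal operator in the basis $\{P_m\}$.

\subsection{Sufficiency}

Assume \eqref{pair}. The matrices of $\cB$ and $\cB'$ in the two orthogonal
bases have finitely many non-zero entries in each row and column. So they have
adjoints $\cB^\dagger$, $\cB'^\dagger$ with respect to $u$ and $v$, which are
again finite operators. Put $\cB_\pm=\cB\pm\cB'\nu$. For any sequence $f$, the
operator $\cB_\pm f\cB_\pm^\dagger$ is diagonal in the basis $\{p_x\}$. Its entry
at $x=km+r_\pm$ is $(c_m^\pm)^2f_mh_x/v(P_m^2)$, and its other entries vanish.
If $f$ is a polynomial in $\mu$, the diagonal operators
\begin{align*}
  \cB_+f\cB_+^\dagger+\cB_-f\cB_-^\dagger
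  &=2\bigl(\cB f\cB^\dagger+\cB'\nu^2f\cB'^\dagger\bigr),\\
  \cB_+\nu f\cB_+^\dagger-\cB_-\nu f\cB_-^\dagger
  &=2\bigl(\cB\nu^2f\cB'^\dagger+\cB'\nu^2f\cB^\dagger\bigr)
\end{align*}
are finite. Let $E$ be their span, for $\deg f\leq3$ and all residue classes.

Let $x=km+r_+$ and $y\neq x$ be large. The entries at $x$ and $y$ are
combinations of the values of $f_1(\mu)+f_2(\mu)\nu$ at no more than four of the
distinct points $(\mu_{m'},\pm\nu_{m'})$. The point $(\mu_m,\nu_m)$ contributes
to $x$, with a non-zero coefficient, and not to $y$. By interpolation, some
element of $E$ separates $x$ from $y$. A complex vector space of finite dimension
is not a countable union of proper subspaces. So one element of $E$ separates all
large pairs. It is a finite operator $\Theta$ with eventually distinct
eigenvalues, and a closure relation follows.

\subsection{Necessity}

Take $\pi$ and $v$ as in the proof of Theorem \ref{thm1}. Let $\theta_i$ be the
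sequence $\eta(km+i)$, $i\in\Z$. These are distinct elements of an integral
domain $\cR$ of exponential polynomials. We choose $\cR$, and a subring $\cR_0$
consisting of finite operators, as follows.

If $\tS\notin\C(t)$, then $\cR=\C[m]$ or $\C[q^{\pm m}]$, and $\cR_0=\C[\mu]$. By
\eqref{mu}, either $\cR$ and $\cR_0$ have the same fraction field, or $\cR_0$ is
the ring of invariants of a reflection $*$. The latter has the form
$m\mapsto c-m$ or $q^m\mapsto cq^{-m}$.

In the Chebyshev case, let $\cR$ be generated by $m$ and by the $q^m$ with $q$ a
multiplier of $T_*$. We allow the two families
\[
  P_m\propto\frac{t^{m+\epsilon}+t^{-m}}{(1+t)^\epsilon},\qquad\epsilon=0,1,
\]
whose functionals differ by a linear factor. Let $*$ be $m\mapsto-\epsilon-m$ and
$\cR_0$ its ring of invariants. For $f\in\cR$, the sequence $f+f^*$ is a finite
operator, namely $f(\partial-\epsilon)+f(-\partial)$ acting on the numerators.

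Choose a polynomial $\varphi(z)$ such that $\varphi r_1$ and $\varphi r_2$ are
polynomials. Its degree $r$ can be put in any residue class modulo $k$. The
operator $\cB_0f\eqdef\varphi(z)f(\pi(z))$ is finite. By \eqref{main},
\[
  u(p_x\,\cB_0P_m)=[z^{-1}]\ p_x\varphi r_1\,(P_mS_v)(\pi(z)),
\]
and this vanishes if $km-x$ exceeds a constant. So $\cB_0$ is a band matrix:
\[
  \cB_0P_m=\sum_{i_1\leq i\leq r}\beta_i(m)\,p_{km+i},\qquad\beta_r(m)\neq0.
\]
It intertwines $\pi(\cH)$ with the Jacobi matrix of $v$.

We now remove diagonals. For a polynomial $f(\theta)=\sum f_n\theta^n$ with
coefficients in $\cR_0$, the operator $\sum\Theta^n\cB_0f_n$ is finite, and its
$i$-th diagonal is $f(\theta_i)\beta_i$. Let $f$ be the product of the minimal
polynomials, with denominators cleared, of the $\theta_i$ in the band other than
$\theta_r$ and $\theta_r^*$. Then $f(\theta_r)$ has finitely many zeros. We
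obtain a finite operator $\cB_1$ with
\begin{equation}
  \cB_1P_m=c_mp_{km+r}+c'_mp_{km+r'},\qquad c_m\neq0\ \text{ for large }m.
  \label{twodiag}
\end{equation}
The second term is present only if $\theta_r^*=\theta_{r'}$ for some $r'<r$. If it
is absent, take $\cB=\cB_1$, $\cB'=0$ and $\nu=1$. Otherwise put
\[
  \nu=\theta_r-\theta_{r'},\qquad\cB=\cB_1\nu^2,\qquad
  \cB'=2\Theta\cB_1-\cB_1(\theta_r+\theta_{r'}).
\]
Both $\nu^2$ and $\theta_r+\theta_{r'}$ lie in $\cR_0$. We have
$\cB'P_m=\nu_m(c_mp_{km+r}-c'_mp_{km+r'})$, and \eqref{pair} follows.

Finally let $\ell=1$, so that $k=1$. Suppose that the second term in
\eqref{twodiag} is present. Then $\theta_i^*=\theta_{r+r'-i}$ for all $i$. We may
assume that $r+r'=2i_0$ is even. Indeed, the parity is changed if $*$ is composed
with a unit shift of $m$. In the Chebyshev case we achieve this by changing
$\epsilon$. Otherwise $N_-$ has a zero, because $\mu$ has a reflection. A
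Christoffel step then preserves \eqref{nonres} and, by \eqref{mu}, shifts $*$ as
required. We repeat the construction with the new $v$.

The $i_0$-th diagonal of $z^{r-i_0}\Theta^n\cB_1$ is
\[
  c_m\,\eta(m+r)^n\,a_{m+i_0+1}\cdots a_{m+r}+c'_m\,\eta(m+r')^n.
\]
For large $m$ it cannot vanish for both $n=0$ and $n=1$. So for one of these it
is non-zero for infinitely many $m$. Since $\theta_{i_0}^*=\theta_{i_0}$, we can
remove all the other diagonals as before. We get a finite operator $\cB$ with
$\cB P_m=c''_mp_{m+i_0}$ and $c''_m\neq0$ for infinitely many $m$. Now $c''_m$ is
the coefficient of $z^{m+i_0}$ in $\cB w^m$, up to the $m$-th power of the leading
coefficient of $\pi$, and so it is an exponential polynomial. The ratios of its
bases are multipliers of $T_*$, so it has finitely many zeros. This proves
\eqref{single}.

\section{Concrete Examples}

Many families of the form \eqref{single} can be found in
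\cite{vz01,duran,di,ad}. The two examples below show that the additional
possibilities in Theorem \ref{thm1} do occur.

\subsection{Generalised Hermite}

The polynomials with weight $|z|^{2\alpha}e^{-z^2}$, $\alpha>0$, are
eigenfunctions of
\[
  \Theta=z\frac{d}{dz}-\frac12\mathcal{D}^2,\qquad
  \mathcal{D}f=f'+\alpha\,\frac{f(z)-f(-z)}{z},
\]
with $\eta(x)=x$. Here $F=(\zeta-z)^3(\zeta+z)$, $\ell=2$, and $S(z)=zS_v(z^2)$
with $v$ a Laguerre functional.

If $2\alpha\notin\Z$, there is no representation \eqref{main} with $k=1$. We have
$S'=(2\alpha/z-2z)S+\text{rational}$. A modification changes the coefficient of
$S$ by a logarithmic derivative, so it keeps both a pole at $0$ and linear
growth. This is impossible for $-\psi/\phi$ with $h=1$. A Pearson equation on one
of the lattices (i)--(iv) would make $S$ algebraic, by Lemma \ref{lem:two}. But
the series $S$ diverges.

\subsection{Chebyshev}

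For $p_x=t^x+t^{-x}$ ($x\geq1$), $z=t+t^{-1}$, every even exponential polynomial
is the eigenvalue of a finite operator. Thus
\[
  \eta(x)=x^2+2^x+2^{-x}+3^x+3^{-x}
\]
satisfies a closure relation. By Theorem \ref{thm1}, such a mixture of
independent exponentials, or of exponentials and powers, occurs only for the
Chebyshev functional.

\section{Summary and Comments}

A closure relation of any order forces a semi-infinite Jacobi matrix to be a
Darboux transform of a classical one, after a polynomial change of the spectral
variable. The lattice comes from an exponent of the recurrence at large degree.
The degrees in the Pearson equation come from counting the zeros of the extreme
coefficient of high powers of the dual operator. Apart from the Chebyshev case,
the five sinusoidal coordinates of \cite{os} are replaced by polynomials in $x$
or Laurent polynomials in $q^x$, on each of $k$ residue classes.

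Theorem \ref{thm2} is a structural criterion. It does not list the parameter
values for which the operators $\cB$ exist, nor those for which the measure is
positive. For differential operators such lists are given in \cite{cs}. We have
also not studied finite matrices with an order $K$ small compared with their
size.

\section*{Appendix A: Estimates at the Fixed Points}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Here we treat the points that are fixed by the shift, and all points in case (0).
At a finite such point $X$ preserves the model, by \eqref{X} and continuity. So
$X$, $X'$ and $X''$ preserve $\cO$, whichever generator of the model is used to
define them.

\paragraph{Difference operators}
At $t=0$ on (iii), solving for the series $\alpha,\beta$ term by term gives a
generator $S_0=\alpha\tS+\beta$ with $gS_0=\rho S_0+\tau$, where
\begin{equation}
  \rho=ct^e,\ \tau=0\quad(e\neq0\text{ or }c\notin q^{\Z}),\qquad\text{or}\qquad
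  \rho=1,\ \tau\in\C.
  \label{normal}
\end{equation}
We use its model. By \eqref{ordN}, $\ord_0N_+=0$ if $(\rho,\tau)=(1,0)$.
Otherwise $\ord_0N_+=1+\max(0,-\ord_0\rho)$.

We claim the following at $t=0$ on (iii) if $(\rho,\tau)\neq(1,0)$, and at
$t=\infty$ on (i) if $\rho(\infty)\neq1$:
\begin{equation}
  \text{all the }c_i\text{ and }c_i\rho_i\text{ have poles of order at most }j+C.
  \label{claim}
\end{equation}
Here $C=0$ on (iii). On (iii), $\ord_0\hat c=2j+\ord_0c_j$, so the claim gives
$\ord_0\hat c\geq j\ord_0N_+$. On (i), $\hat c$ is a constant multiple of $c_j$,
so it gives the improvement of \eqref{growth} used in \S\ref{sec:count}.

Let $D$ be the largest pole order of the $c_i$, and $I$ the set of indices where
it is attained. Let $s(y)=\sum_{i\in I}s_iy^i$, where $s_i$ is the leading
coefficient of $c_i$. On (iii), $Xt^n\in\cO$ gives $s(q^n)=0$ for $0\leq n<D$. On
(i), write $Xg^j=\sum f_l(g-1)^l$. Then \eqref{C} gives $\deg f_l\leq l+C$, so $s$
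vanishes at $y=1$ to order at least $D-C$. In both cases $I$ has diameter at least
$D-C$. The same holds for the data $D'$, $I'$ of $X'$.

If $\rho$ has a finite value $c\neq0,1$, then $D'=D$ and the symbol of $X'$ is
$s(cy)$. This gives $s$ another $D-C$ roots. If $\rho=1$ and $\tau\neq0$ on (iii),
then $X''=\tau\sum ic_ig^i$, so the roots $q^n$ are double. In both cases
$2(D-C)\leq2j$.

Suppose that $\rho$ has order $e\neq0$. Reversing the sign of the index if
necessary, let $e>0$. Since $\rho_i$ has order $ei$, we have $\max I'\leq\min I$.
If $\min I<0$, then $I'\subset[-j,0]$ and $D\leq D'\leq j+C$. If $\min I\geq0$,
then $D\leq j+C$. In that case either $I'\subset[-j,0]$ and $D'\leq j+C$, or $I'$
contains a positive index and $D'\leq D$. This proves \eqref{claim}.

\paragraph{Differential operators}
In case (a), $\tS'=\rho\tS+\tau$ with $\rho,\tau\in\C(w)$. Write
\[
  X=\sum_{i\leq J}c_i\partial^i,\qquad X'=\sum_{i\leq J}c_i(\partial+\rho)^i,
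  \qquad c_J\neq0,\quad J\to\infty.
\]
At each finite pole of $\rho$ or $\tau$ choose a formal generator in normal form.
Either $\tau=0$ and $\rho$ is a principal part other than $n/\varepsilon$,
$n\in\Z$; or $\rho=0$ and $\tau=c/\varepsilon$ with $c\in\C$. After this
modification \eqref{pearson} holds, with $\ord_P\phi$ equal to the pole order
$\kappa$ of $(\rho,\tau)$. We claim that
\begin{equation}
  \ord_Pc_J\geq\tfrac12\kappa J.
  \label{diffbound}
\end{equation}

Let $\kappa=1$. Write $X=\varepsilon^{-D}(s(\varepsilon\partial)+O(\varepsilon))$
with $s\neq0$, $\deg s\leq J$. Then $s(n)=0$ for $0\leq n<D$. If
$\rho=c/\varepsilon$ with $c\notin\Z$, then $X'$ gives $s(n+c)=0$ as well. If
$\rho=0$, then $X''$ gives $s'(n)=0$. So $2D\leq J$, and
$\ord_Pc_J\geq J-D\geq J/2$.

Now let $\kappa\geq2$, or let $P=\infty$ and $e\eqdef\deg\rho\geq0$. Put
$R=|\rho|$ in the absolute value at $P$. Then $|f'|<R|f|$ for all $f\neq0$. Define
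$\|X\|=\max|c_i|R^i$, and let $s(y)$ collect the leading terms of $\sum c_iy^i$
for this norm. The operator $X'$ has the same norm, and its symbol is $s$
translated by the leading term of $\rho$. As $\deg s\leq J$, one of the two symbols
vanishes at $y=0$ to an order $i\leq J/2$. Hence
\[
  |c_J|R^J\leq\|X\|=|c|R^i,
\]
where $c$ is the coefficient of $\partial^i$ in $X$ or in $X'$. At a finite point
$|c|\leq1$, which gives \eqref{diffbound}. At infinity $\deg c\leq i+C$ by
\eqref{C}, which gives $\deg c_J\leq\frac12(1-e)J+C$.

Sum \eqref{diffbound} over the finite points and let $J\to\infty$. If $e\geq0$,
then $\deg\phi\leq1-e$ and $\deg\psi=\deg\phi+e\leq1$. If $e<0$ or $\rho=0$, the
bound $\deg c_J\leq J+C$ gives $\deg\phi\leq2$, and $\deg\psi<\deg\phi$. This
proves the assertion of \S\ref{sec:count} in case (a).

\begin{thebibliography}{99}

\bibitem{kls}
R.~Koekoek, P.\,A.~Lesky and R.\,F.~Swarttouw, {\it Hypergeometric Orthogonal
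Polynomials and Their $q$-Analogues}, Springer (2010).

\bibitem{bochner}
S.~Bochner, ``\"Uber Sturm-Liouvillesche Polynomsysteme,'' Math. Z. {\bf 29}
(1929) 730--736.

\bibitem{leonard}
D.\,A.~Leonard, ``Orthogonal polynomials, duality and association schemes,''
SIAM J. Math. Anal. {\bf 13} (1982) 656--663.

\bibitem{gh}
F.\,A.~Gr\"unbaum and L.~Haine, ``The $q$-version of a theorem of Bochner,''
J. Comput. Appl. Math. {\bf 68} (1996) 103--114.

\bibitem{terw}
P.~Terwilliger, ``Two linear transformations each tridiagonal with respect to an
eigenbasis of the other,'' Linear Algebra Appl. {\bf 330} (2001) 149--203.

\bibitem{vz}
L.~Vinet and A.~Zhedanov, ``Generalized Bochner theorem: characterization of the
Askey-Wilson polynomials,'' J. Comput. Appl. Math. {\bf 211} (2008) 45--56.

\bibitem{os}
S.~Odake and R.~Sasaki, ``Orthogonal polynomials from hermitian matrices,''
J. Math. Phys. {\bf 49} (2008) 053503.

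\bibitem{odake}
S.~Odake, ``Recurrence relations of the multi-indexed orthogonal polynomials IV:
closure relations and creation/annihilation operators,'' arXiv:1606.02836.

\bibitem{odake2}
S.~Odake, ``Dual polynomials of the multi-indexed ($q$-)Racah orthogonal
polynomials,'' arXiv:1805.00345.

\bibitem{krall}
H.\,L.~Krall, ``Certain differential equations for Tchebycheff polynomials,''
Duke Math. J. {\bf 4} (1938) 705--718.

\bibitem{askey}
R.~Askey, problem in {\it Orthogonal Polynomials and their Applications},
C.~Brezinski, L.~Gori and A.~Ronveaux (eds.), Baltzer (1991), p.~418.

\bibitem{gy}
F.\,A.~Gr\"unbaum and M.~Yakimov, ``Discrete bispectral Darboux transformations
from Jacobi operators,'' arXiv:math/0012191.

\bibitem{vz01}
L.~Vinet and A.~Zhedanov, ``Generalized little $q$-Jacobi polynomials as
eigensolutions of higher-order $q$-difference operators,'' Proc. Amer. Math. Soc.
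{\bf 129} (2001) 1317--1327.

\bibitem{hi}
L.~Haine and P.~Iliev, ``Askey-Wilson type functions with bound states,''
Ramanujan J. {\bf 11} (2006) 285--329.

\bibitem{duran}
A.\,J.~Dur\'an, ``Orthogonal polynomials satisfying higher-order difference
equations,'' Constr. Approx. {\bf 36} (2012) 459--486.

\bibitem{di}
A.\,J.~Dur\'an and M.\,D.~de la Iglesia, ``Constructing bispectral orthogonal
polynomials from the classical discrete families of Charlier, Meixner and
Krawtchouk,'' arXiv:1307.1326.

\bibitem{ad}
R.~\'Alvarez-Nodarse and A.\,J.~Dur\'an, ``Using $\mathcal{D}$-operators to
construct orthogonal polynomials satisfying higher order $q$-difference
equations,'' arXiv:1309.3296.

\bibitem{cs}
K.~Castillo and B.~Shapiro, ``The solution of the Bochner--Krall problem,''
arXiv:2611.11742.

\bibitem{tvz}
S.~Tsujimoto, L.~Vinet and A.~Zhedanov, ``Dunkl shift operators and Bannai-Ito
polynomials,'' Adv. Math. {\bf 229} (2012) 2123--2158.

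\bibitem{dg}
J.\,J.~Duistermaat and F.\,A.~Gr\"unbaum, ``Differential equations in the spectral
parameter,'' Comm. Math. Phys. {\bf 103} (1986) 177--240.

\bibitem{magnus}
A.\,P.~Magnus, ``Associated Askey-Wilson polynomials as Laguerre-Hahn orthogonal
polynomials,'' Lecture Notes in Math. {\bf 1329}, Springer (1988) 261--278.

\bibitem{ss}
R.~Sch\"afke and M.\,F.~Singer, ``Consistent systems of linear differential and
difference equations,'' J. Eur. Math. Soc. {\bf 21} (2019) 2751--2792.

\bibitem{bhy}
B.~Bakalov, E.~Horozov and M.~Yakimov, ``General methods for constructing
bispectral operators,'' Phys. Lett. A {\bf 222} (1996) 59--66.

\bibitem{lech}
C.~Lech, ``A note on recurring series,'' Ark. Mat. {\bf 2} (1953) 417--421.

\bibitem{ars}
N.\,M.~Atakishiyev, M.~Rahman and S.\,K.~Suslov, ``On classical orthogonal
polynomials,'' Constr. Approx. {\bf 11} (1995) 181--226.

\bibitem{cmp}
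K.~Castillo, D.~Mbouna and J.~Petronilho, ``On the functional equation for
classical orthogonal polynomials on lattices,'' arXiv:2102.00033.

\bibitem{zhed}
A.~Zhedanov, ``Rational spectral transformations and orthogonal polynomials,''
J. Comput. Appl. Math. {\bf 85} (1997) 67--86.

\bibitem{abramov}
S.\,A.~Abramov, ``Rational solutions of linear differential and difference
equations with polynomial coefficients,'' USSR Comput. Math. Math. Phys. {\bf 29}
(1989) 7--12.

\end{thebibliography}

\providecommand{\texorpdfstring}[2]{#1}
\end{document}
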